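\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\pf}{\noindent{\bf Proof}.\ \ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Open four-manifolds with positive isotropic curvature and without bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a complete noncompact 4-manifold with isotropic curvature at least $1$ and with $\inf\sec>-2$ is diffeomorphic to a (possibly infinite) connected sum of copies of $\Sp^4$, $\mathbb{RP}^4$ and isometric quotients of $\Sp^3\times\R$. No upper curvature bound, growth condition or noncollapsing is assumed, and the constant $-2$ is sharp. The bound on the sectional curvature can be weakened to a sharp bound on the bi-Ricci curvature. We also get the same decomposition under quadratic decay, again with the sharp constant. The proof cuts the manifold along $\mu$-bubbles and closes up the pieces conformally.
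\end{abstract}

\section{Introduction}

Compact manifolds with positive isotropic curvature (PIC) have been classified by means of Ricci flow with surgery; see \cite{H97} and \cite{CTZ} for dimension four, and \cite{B19}, \cite{BT} and the references there for higher dimensions. Huang showed that an open manifold with uniformly positive isotropic curvature and bounded geometry is a connected sum of standard pieces, for $n=4$ in \cite{Hu15} and for $n\geq12$ in \cite{Hu23}. Bounded geometry is needed there in order to run the flow. In the parallel theorem on 3-manifolds with uniformly positive scalar curvature, this assumption was removed by Gromov \cite{G} and Wang \cite{W}. For isotropic curvature it cannot simply be dropped (Proposition \ref{examples}). In this paper we replace it, in dimension four, by an optimal lower curvature bound.

For a Riemannian 4-manifold $(M,g)$ let
\begin{align*}
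I&=\min\,(R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}),\\
B&=\min\,(\Ric_{11}+\Ric_{22}-R_{1212}),
\end{align*}
where the minima are taken over all orthonormal frames at a point. So $I$ is the least isotropic curvature, and $B$ is the least bi-Ricci curvature of Shen and Ye \cite{SY}. On the unit cylinder $\Sp^3\times\R$ we have $I=B=2$.

A \emph{standard manifold} is $\Sp^4$, $\mathbb{RP}^4$, or a quotient $(\Sp^3\times\R)/G$, where $G$ is a discrete group of isometries acting freely. A \emph{connected sum} of countably many manifolds is formed by deleting the interiors of a locally finite family of disjoint closed balls and gluing the boundary spheres in pairs. The two balls of a pair may lie in the same summand, as in \cite{Hu23}. Orbifold connected sums are defined in the same way, with balls $D^4/\Gamma$.

Our main result is the following.

\begin{thm}\label{main}
Let $(M,g)$ be a complete, connected, noncompact 4-manifold with $I\geq\sigma>0$ and $B\geq-\beta$, where $\beta<\sigma$ are constants. Then $M$ is diffeomorphic to a (possibly infinite) connected sum of standard manifolds.
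\end{thm}

\noindent (Conversely, every such sum has a complete metric with $I\geq1$ and $B\geq1$; see Section 4. In particular, infinitely many different summands may occur.) Theorem \ref{main} contains the following statement.

\begin{cor}\label{sec}
Let $(M,g)$ be a complete, connected, noncompact 4-manifold with $I\geq\sigma>0$. Suppose that $\inf\sec>-2\sigma$, or that the sum of the two lowest Ricci eigenvalues has infimum greater than $-3\sigma$. Then the conclusion of Theorem \ref{main} holds.
\end{cor}

The method also allows the curvature to decay.

\begin{thm}\label{decay}
Let $(M,g)$ be a complete, connected, noncompact 4-manifold with $I>0$, and let $r$ be the distance from a point. If
\[
\liminf_{r\to\infty}\ r^2\min(I,B)>\tfrac12,
\]
then the conclusion of Theorem \ref{main} holds.
\end{thm}

All these constants are sharp. A metric on $\R^2\times\Sp^2$, modelled on the examples of Chow and Wang \cite{CW}, shows that Theorem \ref{main} and both parts of Corollary \ref{sec} fail at the endpoint. A metric on $\R^3\times\Sp^1$ does the same for Theorem \ref{decay}. We do not classify the manifolds beyond these thresholds, and our argument is special to dimension four. Compare Theorem \ref{decay} with the results for scalar curvature on 3-manifolds in \cite{BGS} and \cite{C}. For the smooth topology of open 4-manifolds under a different hypothesis, namely nonnegative second intermediate Ricci curvature, see Chen and Ma \cite{CM}.

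We never run the Ricci flow on $M$. Following the strategy for scalar curvature in \cite{G}, we cut $M$ along $\mu$-bubbles; these were combined with bi-Ricci curvature by Xu \cite{X}. The difficulty is to close up the pieces. Doubling preserves PIC when the boundary is two-convex \cite{Cho}, but a $\mu$-bubble comes with pointwise information only on its mean curvature. We attach a product collar to the boundary and use the conformal covariance of $I$ in dimension four (cf.\ \cite{CZ14}). The energy of the collar is bounded below in terms of the square root of a Schr\"odinger operator on the bubble. By stability, this square root compensates for the failure of two-convexity.

The Ricci flow with surgery enters through two known results, which we apply only to compact orbifolds.

\medskip
\noindent{\bf Theorem A} (Chen--Tang--Zhu, Theorem 2.1 in \cite{CTZ}). {\it A compact connected PIC 4-orbifold with at most isolated singularities is diffeomorphic to a finite orbifold connected sum of spherical orbifolds with at most isolated singularities.}

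\medskip
\noindent{\bf Theorem B} (Huang, the compact case of Theorem 1.3 in \cite{Hu15}). {\it A compact connected PIC 4-orbifold is diffeomorphic to a finite orbifold connected sum of spherical orbifolds $\Sp^4/\Delta$, with $\Delta\subset O(5)$ finite.}

\medskip
\noindent We use Theorem B only for manifolds with mirror boundary, and only in the proof of Theorem \ref{main}. Theorem \ref{decay}, which includes the case $\beta<0$ of Theorem \ref{main}, needs only Theorem A.

In Section 2 we give a criterion for closing up a compact manifold with boundary. In Section 3 we cut $M$ into pieces which satisfy this criterion. In Section 4 we prove the theorems and give the examples.

\section{Closing up a manifold with boundary}

Each isotropic curvature of a 4-manifold is the sum of $R/3$ and a term linear in the Weyl tensor. Hence
\begin{equation}\label{conf}
I_{u^2g}=u^{-3}(-2\Delta u+I_gu).
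\end{equation}
For a Riemannian 4-manifold or orbifold $X$ we put
\[
E_X(u)=\int_X 2|\nabla u|^2+Iu^2 .
\]
Suppose that $X$ is a closed orbifold and $E_X(u)\geq c\int u^2$ for all $u$, with $c>0$. Then $X$ has a conformal PIC metric. Indeed, choose a smooth function $V$ with $I-c/2\leq V\leq I$, and use a positive first eigenfunction of $-2\Delta+V$ in (\ref{conf}).

The isotropic curvature of a frame equals $\Rm(\varphi,\varphi)+\Rm(\psi,\psi)$, where $\varphi=e_1\wedge e_3-e_2\wedge e_4$ and $\psi=e_1\wedge e_4+e_2\wedge e_3$. Given a unit vector $\nu$, we can write $\varphi=\nu\wedge X+*X$ and $\psi=\nu\wedge Y+*Y$. Here $X,Y\in\nu^\perp$ are orthonormal, and $*$ is the Hodge star of $\nu^\perp$ for a suitable orientation. This has two consequences. First, if $k$ is a metric on a 3-manifold and $\rho=\rho_k$ is its lowest Ricci eigenvalue, then
\begin{equation}\label{prod}
I_{k+dt^2}=\rho_k .
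\end{equation}
Second, suppose that the only nonzero components of a curvature tensor, up to its symmetries, are $R(\nu,X,\nu,Y)=S(X,Y)$ with $X,Y\perp\nu$. Then its least isotropic curvature is the sum of the two lowest eigenvalues of $S$.

\begin{lem}\label{collar}
Let $(\Sigma,k)$ be a closed 3-manifold, let $L>0$, and let $f\geq0$ be a continuous function on $\Sigma$ such that
\begin{equation}\label{spec}
\int_\Sigma 2|\nabla v|^2+\rho v^2\ \geq\ \frac12\int_\Sigma(f^2-L^{-2})v^2\qquad\text{for all } v .
\end{equation}
Then every $H^1$ function $u$ on the product $\Sigma\times[0,L]$ satisfies
\[
E_{\Sigma\times[0,L]}(u)\geq\int_\Sigma(f-L^{-1})\,u(\cdot,0)^2 .
\]
If $u(\cdot,0)=0$ and $u\neq0$, the inequality is strict.
\end{lem}

\pf Let $y\geq0$ and $p(t)=(y-L^{-1})(1-t/L)$. Then
\[
\tfrac12(y^2-L^{-2})+p'-\tfrac12p^2\geq\tfrac12(y^2-L^{-2})-L^{-1}(y-L^{-1})-\tfrac12(y-L^{-1})^2=0 .
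\]
For a function $\phi(t)$, the inequality $(\phi'+p\phi/2)^2\geq0$ reads $2\phi'^2\geq-(p\phi^2)'+(p'-p^2/2)\phi^2$. So
\begin{equation}\label{oned}
\int_0^L2\phi'^2+\tfrac12(y^2-L^{-2})\phi^2\ \geq\ (y-L^{-1})\phi(0)^2 .
\end{equation}
Let $P=2(-2\Delta_k+\rho)+L^{-2}$. By (\ref{spec}), $P\geq f^2\geq0$ as quadratic forms. We expand $u$ in eigenfunctions of $P$ and apply (\ref{oned}) to each coefficient, with $y^2$ the eigenvalue. With $v=u(\cdot,0)$ we get
\[
E_{\Sigma\times[0,L]}(u)\geq\langle(P^{1/2}-L^{-1})v,v\rangle .
\]
Now $P^{1/2}\geq f$ by the L\"owner--Heinz inequality. For our unbounded operator this follows from the formula
\[
\langle P^{1/2}v,v\rangle=\frac2\pi\int_0^\infty\inf_w\big(s^{-2}\langle Pw,w\rangle+\|v-w\|^2\big)\,ds,
\]
which holds for every nonnegative self-adjoint operator by the spectral theorem. Finally, if $\phi(0)=0$, then $\int\phi'^2\geq\frac{\pi^2}{4L^2}\int\phi^2$. This gives the last assertion.
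\eop

We call a metric $k$ on a closed 3-manifold \emph{admissible} if the first eigenvalue of $-2\Delta_k+\rho_k$ is positive. This condition is scale invariant and $C^2$-open. The next lemma is needed only for Theorem \ref{decay}.

\begin{lem}\label{path}
An admissible metric $k$ on a closed connected 3-manifold $\Sigma$ can be joined to a metric of constant curvature $1$ by a smooth path of admissible metrics.
\end{lem}

\pf By (\ref{conf}) and (\ref{prod}), $k$ is admissible if and only if there is a smooth function $w>0$ on $\Sigma$ such that $w^2(k+d\theta^2)$ is a PIC metric on $\Sigma\times\Sp^1$. Let $G(t)$ be the maximal Ricci flow starting from this metric. It is PIC \cite{H97}, so it becomes singular in finite time. It is also $O(2)$-invariant, so
\[
G(t)=w_t^2(k_t+d\theta^2),
\]
and every $k_t$ is admissible. The $\theta\theta$-component of the flow equation says that $\psi=\log w_t$ solves $\partial_t\psi=\Delta_G\psi$. Hence $(\partial_t-\Delta_G)|\nabla\psi|^2=-2|\nabla^2\psi|^2$, and both $|\psi|$ and $|\nabla\psi|$ stay bounded.

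Choose $(x_i,t_i)$ such that $Q_i=|\Rm|(x_i,t_i)\to\infty$ is the maximum of $|\Rm|$ up to time $t_i$. By Perelman's noncollapsing theorem \cite{P}, the rescaled flows subconverge to a complete nonflat ancient flow with bounded curvature. It has $R>0$ by the strong maximum principle. By Hamilton's pinching estimates (Theorems B1.1 and B2.3 in \cite{H97}; see also Section 2 of \cite{CTZ}), it has nonnegative curvature operator and satisfies $I\geq cR$ for some $c>0$.

The slices $(\Sigma,Q_iw_{t_i}^2k_{t_i})$ are totally geodesic, so their curvature and its derivatives are uniformly bounded. They are noncollapsed, since $\max w_t/\min w_t$ is bounded. Thus, based at $x_i$, they subconverge to a complete 3-manifold $N$. In the rescaled metrics $|\nabla\psi|\to0$, while $-\nabla^2w/w$ is a component of the curvature tensor and so has bounded derivatives. Therefore $\psi(\cdot,t_i)-\psi(x_i,t_i)\to0$ smoothly on compact sets, and the last time slice of the limit flow is $N\times\R$.

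So $N$ has bounded nonnegative sectional curvature, and $\Ric\geq cR>0$ by (\ref{prod}). Such a 3-manifold is compact, by a theorem of Chen and Zhu \cite{CZ00}. It follows that constant multiples of $k_{t_i}$ converge globally to $N$, and $k_{t_i}$ has positive Ricci curvature for large $i$. We continue the path by the normalized Ricci flow on $\Sigma$, which keeps $\Ric>0$ and converges to a round metric \cite{H82}. By openness the resulting path can be smoothed.
\eop

Let $W$ be a compact Riemannian 4-manifold with boundary $\Sigma$ and outward unit normal $\nu$. We denote by $\lambda_1\leq\lambda_2\leq\lambda_3$ the eigenvalues of the second fundamental form $A=\nabla\nu$, and by $H$ their sum. We write $W^m$ for the orbifold obtained by regarding $\Sigma$ as a mirror. A metric on $W^m$ is a smooth metric on the double of $W$ which is invariant under the reflection.

\begin{prop}\label{close}
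Suppose that there are constants $L,c>0$ and continuous functions $\kappa,f\geq0$ on $\Sigma$ such that (\ref{spec}) holds and
\begin{gather}
E_W(u)\geq\int_\Sigma\kappa u^2+c\int_Wu^2\quad\text{for all }u,\label{inner}\\
\kappa+\lambda_1+\lambda_2+f-L^{-1}\geq0\quad\text{on }\Sigma.\label{sum}
\end{gather}

(a) The orbifold $W^m$ has a PIC metric.

(b) Suppose in addition that the induced metric $k$ is admissible. Then each component of $\Sigma$ is a spherical space form $\Sp^3/\Gamma$, and gluing in a ball $D^4/\Gamma$ along each component gives a closed orbifold with a PIC metric.
\end{prop}

\pf Attach the product $\Sigma\times[0,L]$ to $W$. In case (a), let $Y$ be the resulting space with $\Sigma\times\{L\}$ as a mirror, so that $Y\cong W^m$.

In case (b), let $k_s$, $s\in[0,1]$, be the path from Lemma \ref{path}, taken to be constant near its ends. After the product we attach $(\Sigma\times[0,T],\,k_{t/T}+dt^2)$. On this part $I\geq\rho_{k_{t/T}}-C/T$. So for large $T$ its form $E$ is positive definite, as we see by integrating slice by slice. We finish with rotationally symmetric caps $D^4/\Gamma$ of positive scalar curvature. They are conformally flat, so $I>0$ on them. Let $Y$ be the closed orbifold thus obtained.

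In both cases $Y$ has a continuous metric which is smooth away from $\Sigma$. Put $a=\lambda_1+\lambda_2$ and
\[
Q(u)=E_W(u)+E_{Y\setminus W}(u)+\int_\Sigma au^2,\qquad u\in H^1(Y).
\]
By Lemma \ref{collar}, (\ref{inner}) and (\ref{sum}), we have $Q(u)\geq c\int_Wu^2$. If $Q(u)=0$, then $u=0$ on $W$. The last assertion of Lemma \ref{collar} and the positivity on the caps then give $u=0$ on $Y$. So $Q$ is positive definite. Since $Q$ is the sum of $2\int|\nabla u|^2$ and a weakly continuous form, we get $Q(u)\geq c'\|u\|_{H^1}^2$ for some $c'>0$.

It remains to smooth the corner (cf.\ \cite{Mi}). Near $\Sigma$ the metric of $W$ is $dt^2+\gamma_t$, $t\leq0$, with $\gamma_0=k$ and $\partial_t\gamma_t|_{t=0}=2A$. For small $d>0$ choose a smooth concave function $\chi\leq0$ such that $\chi(t)=t$ for $t\leq-d$, $\chi(t)=0$ for $t\geq d$, and $|\chi''|\leq C/d$. Let $g_d$ be the smooth metric on $Y$ which equals $dt^2+\gamma_{\chi(t)}$ for $|t|\leq d$ and is unchanged elsewhere. For $|t|\leq d$ and vectors $X,X'$ tangent to $\Sigma$,
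\[
R(\partial_t,X,\partial_t,X')=-\chi''(t)A(X,X')+O(1),
\]
and the other components of the curvature are $O(1)$. By the observation after (\ref{prod}), $I_{g_d}\geq-\chi''a-C$ there. The measure $-\chi''dt$ is a probability measure on $[-d,d]$. Moreover, for $|t|\leq d$,
\[
\int_\Sigma u(\cdot,t)^2\leq C\|u\|_{H^1}^2,\qquad\int_\Sigma|u(\cdot,t)^2-u(\cdot,0)^2|\leq Cd^{1/2}\|u\|_{H^1}^2 .
\]
Hence $E_{(Y,g_d)}(u)\geq Q(u)-Cd^{1/2}\|u\|^2_{H^1}$. For small $d$ this is at least $\frac{c'}2\|u\|_{H^1}^2$, so $g_d$ is conformal to a PIC metric.
\eop

\section{Existence of a decomposition along $\mu$-bubbles}

We recall the basic facts about $\mu$-bubbles (see \cite{G}, \cite{Z} and \cite{CL}). Let $N$ be a compact connected Riemannian 4-manifold whose boundary is divided into two nonempty unions of components $\partial_\pm N$. Let $h$ be a smooth function on $\operatorname{int}N$ which tends to $+\infty$ at $\partial_-N$ and to $-\infty$ at $\partial_+N$. Fix a collar $\Omega_0$ of $\partial_-N$. Consider the functional
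\[
\mathcal H^3(\partial^*\Omega\cap\operatorname{int}N)-\int_N(1_\Omega-1_{\Omega_0})h
\]
on the sets of finite perimeter with $\Omega\triangle\Omega_0\Subset\operatorname{int}N$. It has a minimizer $\Omega$, and $\Sigma=\partial\Omega\cap\operatorname{int}N$ is a smooth closed two-sided hypersurface. (Orientability plays no role in this.) With $\nu$ pointing out of $\Omega$, we have $H=h$ on $\Sigma$, and
\begin{equation}\label{stab}
\int_\Sigma|\nabla v|^2\geq\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)-|\nabla h|\big)v^2\qquad\text{for all }v .
\end{equation}
The complement of $\Omega$ is a minimizer for $-h$. So everything below applies to both sides of $\Sigma$.

\begin{lem}\label{alg} (cf.\ \cite{SY} and \cite{X} for (\ref{gauss}))
Define continuous functions $q,y\geq0$ on $\Sigma$ by
\[
q^2=\min_{\{i,j,l\}=\{1,2,3\}}\big(\lambda_i^2+(\lambda_j-\lambda_l)^2\big),\qquad y^2=H^2+q^2 .
\]
Then $y\geq\lambda_3$ and $q\geq\lambda_3-\max(H,0)$, and for all $v$,
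\begin{equation}\label{gauss}
\int_\Sigma2|\nabla v|^2+\rho v^2\geq\int_\Sigma\big(B-|\nabla h|+\tfrac12y^2\big)v^2 .
\end{equation}
\end{lem}

\pf Let $m_i=|A|^2+H\lambda_i-\lambda_i^2$. Expanding, we find
\[
2m_i=H^2+\lambda_i^2+(\lambda_j-\lambda_l)^2=\lambda_j^2+\lambda_l^2+(\lambda_i+\lambda_j)^2+(\lambda_i+\lambda_l)^2 .
\]
So $y^2=2\min_im_i$, and the two expressions together show that $y^2\geq\lambda_3^2$.

For a unit tangent vector $e$ of $\Sigma$ the Gauss equation gives
\[
\Ric_\Sigma(e,e)=\Ric(e,e)-R(e,\nu,e,\nu)+HA(e,e)-|Ae|^2 .
\]
Thus $\rho+\Ric(\nu,\nu)+|A|^2\geq B+y^2/2$, and (\ref{gauss}) follows from (\ref{stab}).

For the bound on $q$ we may assume that $\lambda_3>\max(H,0)$. Then $\lambda_1+\lambda_2<0$, so $\lambda_1<0$. The terms with $i=2,3$ in the definition of $q^2$ are at least $\lambda_3^2$. If $\lambda_2\leq0$, so is the term with $i=1$. If $\lambda_2>0$, we use instead $|\lambda_1|>-\lambda_1-\lambda_2=\lambda_3-H$.
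\eop

The next lemma uses the minimizing property of $\Omega$, and not only its stability.

\begin{lem}\label{trace}
Let $K:\R\to[0,\infty)$ be a Lipschitz function which vanishes near $+\infty$, and let $\kappa=K\circ h$. Then for all smooth $u$,
\[
\int_\Sigma\kappa u^2\leq\int_\Omega2|\nabla u|^2+Zu^2,\qquad\text{where } Z=\tfrac12\kappa^2+h\kappa+|\nabla\kappa| .
\]
\end{lem}

\pf The function $\phi=\kappa u^2$ on $\overline\Omega$ is Lipschitz, and its support is a compact subset of $\operatorname{int}N$. For almost every $s>0$, comparing $\Omega$ with $\Omega\setminus\{\phi>s\}$ gives
\[
\mathcal H^3(\Sigma\cap\{\phi>s\})\leq\mathcal H^3(\Omega\cap\{\phi=s\})+\int_{\Omega\cap\{\phi>s\}}h .
\]
Integrating in $s$ we get $\int_\Sigma\phi\leq\int_\Omega|\nabla\phi|+h\phi$. Now use
$|\nabla\phi|\leq|\nabla\kappa|u^2+2|\nabla u|^2+\frac12\kappa^2u^2$.
\eop

\begin{thm}\label{cut}
Let $(M,g)$ be as in Theorem \ref{main} or Theorem \ref{decay}. Then there is a locally finite family of disjoint closed two-sided hypersurfaces which cuts $M$ into compact pieces, each satisfying the hypotheses of Proposition \ref{close}. In the case of Theorem \ref{decay} the induced metrics on the hypersurfaces are admissible.
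\end{thm}

\pf Let $r$ be the distance from a point. For small $\alpha>0$ choose a smooth function $s$ on $M$ with $|\nabla s|\leq1$ and $|s-(1-\alpha)r|\leq1$. In each case below we specify, for every large $s_0$, a bounded interval $(s_0,s_1)$ and a function $\eta$ on it which decreases from $+\infty$ to $-\infty$.

By Sard's theorem we can choose a sequence of such intervals which tend to infinity, have disjoint closures, and whose endpoints are regular values of $s$. In each band $\{s_0\leq s\leq s_1\}$ put $h=\eta\circ s$. In each component of the band which meets both boundary levels we take a $\mu$-bubble. The bubbles in one band separate $\{s\leq s_0\}$ from $\{s\geq s_1\}$. So all the bubbles together cut $M$ into compact pieces.

Let $W$ be a piece. In each band we replace $h$ by $-h$ if necessary, so that $W$ lies on the side called $\Omega$. Then $H=h$ on $\partial W$ for the outward normal. Since $I>0$ on $W$, Lemma \ref{trace} gives (\ref{inner}) as soon as $I-Z$ has a positive essential lower bound on the part of $W$ inside the bands.

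\medskip
\emph{The case of Theorem \ref{main}.} Choose $\sigma'$ with $\max(\beta,0)<\sigma'<\sigma$, and rescale so that $\sigma'=\frac12$. Then
\[
I\geq\tfrac12+\varepsilon,\qquad B\geq-\tfrac12+\varepsilon
\]
for some $\varepsilon>0$. Fix $0<\delta<\min(\varepsilon/3,1/8)$. Let $\eta(s)=\cot(\delta(s-s_0))$ and $s_1=s_0+\pi/\delta$. Then $|\nabla h|\leq\delta(1+h^2)$. We take
\[
L=1,\qquad\kappa=\max(1-h+2\delta|h|,\,0),\qquad f^2=2B-2|\nabla h|+y^2+1 .
\]
Where $\kappa>0$ we have $|\nabla\kappa|\leq2|\nabla h|$, and hence
\begin{align*}
Z&\leq\tfrac12\big((1+2\delta|h|)^2-h^2\big)+2\delta(1+h^2)\\
&\leq\tfrac12+3\delta+(3\delta+2\delta^2-\tfrac12)h^2\ \leq\ \tfrac12+3\delta .
\end{align*}
Elsewhere $Z=0$ almost everywhere. So (\ref{inner}) holds.

On $\partial W$ we have $y\geq|H|$ and
\[
f^2\geq2(\varepsilon-\delta)+y^2-2\delta H^2\geq(y-2\delta|H|)^2 .
\]
Thus $f$ is well defined, and (\ref{spec}) is just (\ref{gauss}). Finally, by Lemma \ref{alg},
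\begin{align*}
\kappa+\lambda_1+\lambda_2+f-1&\geq(1-H+2\delta|H|)+(H-\lambda_3)+(y-2\delta|H|)-1\\
&=y-\lambda_3\geq0 .
\end{align*}
This is (\ref{sum}).

\medskip
\emph{The case of Theorem \ref{decay}.} If $\alpha$ is small, there is $C_0>\frac12$ with $\min(I,B)>C_0/s^2$ wherever $s$ is large. Put $\omega=(C_0/2-1/4)^{1/2}$ and
\[
\eta(s)=\frac{1+2\omega\cot(\omega\log(s/s_0))}{s},\qquad s_1=s_0e^{\pi/\omega}.
\]
Then $-\eta'=C_0/s^2+\eta^2/2$, so
\[
|\nabla h|<\min(I,B)+\tfrac12h^2 .
\]
We take
\[
\kappa=\max(-h,0),\qquad f^2=2B-2|\nabla h|+y^2 .
\]
On $\{h<0\}$ we have $Z=|\nabla h|-h^2/2$, and elsewhere $Z=0$ almost everywhere. As $W\cap\{h\leq0\}$ is compact, (\ref{inner}) holds.

On $\partial W$ we have $f^2>y^2-H^2=q^2$. So by (\ref{gauss}) the induced metric is admissible, and (\ref{spec}) holds for every $L$. By Lemma \ref{alg},
\[
\kappa+\lambda_1+\lambda_2+f>\max(H,0)-\lambda_3+q\geq0 .
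\]
Hence (\ref{sum}) holds for large $L$.
\eop

\section{Proof of Theorems \ref{main} and \ref{decay}}

We need two topological lemmas.

\begin{lem}\label{assemble} (cf.\ Section 5 of \cite{CTZ}, and \cite{Hu15})
Let a connected 4-manifold $M$ be an orbifold connected sum of countably many spherical orbifolds with at most isolated singularities. Then $M$ is a connected sum of standard manifolds.
\end{lem}

\pf We use two facts from \cite{CTZ}. First, if we delete a ball about each singular point of such a spherical orbifold, we get one of
\[
\Sp^4,\quad\mathbb{RP}^4,\quad\Sp^3/\Gamma\times[-1,1],\quad(\Sp^3/\Gamma\times[-1,1])/\big((x,t)\sim(\iota x,-t)\big),
\]
where $\iota$ is a free isometric involution. Second, every diffeomorphism between spherical 3-dimensional space forms is isotopic to an isometry (see \cite{Mc}).

Since $M$ is a manifold, every singular point is used in the sum. We first perform the sums at the singular points, with isometries as gluing maps. These join pieces of the last two types into finite or infinite chains, or into cycles. Each resulting component has a complete metric locally isometric to $\Sp^3\times\R$, and so it is standard. The remaining sums are ordinary connected sums.
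\eop

By a \emph{handlebody} we mean a compact connected 4-orbifold obtained by attaching 1-handles to finitely many balls $D^4/\Gamma_i$, where each $\Gamma_i$ acts freely on $\Sp^3$. The following is an orbifold version of a theorem of Laudenbach and Po\'enaru \cite{LP}.

\begin{lem}\label{LP}
Let $V,V'$ be handlebodies. Every diffeomorphism $\varphi:\partial V\to\partial V'$ extends to a diffeomorphism $V\to V'$. Consequently $V\cup_\varphi V'$ is a connected sum of spherical orbifolds with at most isolated singularities.
\end{lem}

\pf Let $\Sigma=\partial V$. Call a finite system $S$ of disjoint 2-spheres in $\Sigma$ \emph{full} if it cuts $\Sigma$ into punctured spherical space forms. For such $S$, attach 3-handles to $\Sigma\times[0,1]$ along $S\times\{1\}$, and fill each new boundary component $\Sp^3/\Gamma$ with $D^4/\Gamma$. The result $V(S)$ is well defined up to diffeomorphism relative to $\Sigma\times\{0\}$, because diffeomorphisms of $\Sp^2$ and of $\Sp^3/\Gamma$ are isotopic to isometries.

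Both $V$ and $V'$ (via $\varphi$) have the form $V(S)$, with $S$ the belt spheres of the 1-handles. So it suffices to show that $V(S)$ does not depend on $S$.

If we add a disjoint sphere to a full system, the system stays full and $V(S)$ does not change. Indeed, space forms are irreducible, so the new sphere bounds a ball in its space form. The new 3-handle therefore splits off an $\Sp^3$, and it is cancelled by the 4-ball which fills this $\Sp^3$. In particular, $V(S)\cong V(S\cup S')\cong V(S')$ for disjoint full systems $S$ and $S'$.

Now let $S,S'$ be full and transverse, with nonempty intersection. Choose an innermost disc in $S'$, with its boundary on a sphere $F\in S$. Surgery of $F$ along this disc gives spheres $F_1,F_2$. We push them off $S$, so that $F,F_1,F_2$ bound a three times punctured 3-sphere. The system $S_1=(S\setminus\{F\})\cup\{F_1,F_2\}$ is full, because erasing $F$ only joins this punctured sphere to the adjacent piece. Both $S$ and $S_1$ are contained in $S\cup\{F_1,F_2\}$, so $V(S)\cong V(S_1)$. Since $S_1$ meets $S'$ in fewer circles than $S$ does, induction completes the proof of the first assertion.

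It follows that $V\cup_\varphi V'$ is the double of $V$, which is a connected sum of the orbifolds $\Sp^4/\Gamma_i$.
\eop

In what follows we use that a connected sum of connected sums is a connected sum of all the summands. This holds because, by the uniqueness of tubular neighborhoods, the deleted balls can be shrunk, and those with regular centers can be moved off the gluing hypersurfaces.

\medskip
\noindent{\bf Proof of Theorem \ref{decay}}.\ \ By Theorem \ref{cut} and Proposition \ref{close}(b), $M$ is an orbifold connected sum of compact PIC orbifolds with at most isolated singularities. Apply Theorem A to each of them, and then use Lemma \ref{assemble}.
\eop

\noindent{\bf Proof of Theorem \ref{main}}.\ \ Let $W$ be a piece given by Theorem \ref{cut}. By Proposition \ref{close}(a) and Theorem B, $W^m$ is a finite orbifold connected sum of spherical orbifolds $\Sp^4/\Delta$. In each summand, every point other than the centers of the deleted balls has the same local group as some point of $W^m$. So, with finitely many exceptions, its points are regular points or mirror points.

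If $\Delta$ contains no reflection, the singularities of $\Sp^4/\Delta$ are therefore isolated. Suppose that $\Delta$ contains a reflection $\tau$. It contains no other, since two reflections have a common fixed 2-sphere. So $\tau$ is central, and $\Delta=\Gamma\times\langle\tau\rangle$, where $\Gamma$ fixes the two poles exchanged by $\tau$. A nontrivial element of $\Gamma$ with a fixed point on the equator would fix a great circle through the poles, which is excluded. Thus $\Gamma$ acts freely on $\Sp^3$, and the summand is $D^4/\Gamma$ with mirror boundary.

A connected sum at two mirror points amounts to attaching a 1-handle. Performing these sums first, we see that $W$ is obtained by orbifold connected sums at interior points from finitely many handlebodies and spherical orbifolds with at most isolated singularities. A handlebody has connected boundary, so there is exactly one handlebody for each component of $\partial W$.

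When we glue the pieces $W$ back together, the handlebodies are glued in pairs along their boundaries. By Lemma \ref{LP}, $M$ is an orbifold connected sum of spherical orbifolds with at most isolated singularities. Lemma \ref{assemble} finishes the proof.
\eop

\noindent{\bf Proof of Corollary \ref{sec}}.\ \ Let $J=R_{1313}+R_{1414}+R_{2323}+R_{2424}$. Averaging over the two signs of $e_4$ gives $J\geq I\geq\sigma$. Since
\begin{equation}\label{bi}
\Ric_{11}+\Ric_{22}-R_{1212}=R_{1212}+J=\tfrac12(\Ric_{11}+\Ric_{22}+J),
\end{equation}
either hypothesis gives $\inf B>-\sigma$.
\eop

\noindent{\bf Remark} (the converse). Standard manifolds have complete metrics with $I,B\geq2$. The condition $\{I>1,\ B>1\}$ is open, convex and $O(4)$-invariant. It is preserved by adding any element of the open cone $\{I>0,\ B>0\}$, which contains the curvature tensor of $\Sp^3\times\R$. So it satisfies the inner cone condition of Hoelzel \cite{Ho}. His construction preserves the condition and turns an arbitrarily small punctured ball into a cylindrical end of any sufficiently small radius. Using balls with summable radii and necks of length at least $1$, we get a complete metric with $I,B>1$ on any connected sum of standard manifolds.

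\medskip
We now show that the constants are sharp.

\begin{prop}\label{examples}
(a) (cf.\ Section 3 of \cite{CW}) For each $\sigma>0$, $\R^2\times\Sp^2$ has a complete metric with $I\geq\sigma$, $B\geq-\sigma$ and $\sec\geq-2\sigma$, for which the sum of any two Ricci eigenvalues is at least $-3\sigma$.

(b) $\R^3\times\Sp^1$ has a complete metric with $I=B>0$ and $r^2I\to\frac12$.

(c) Neither manifold is a connected sum of standard manifolds.
\end{prop}

\pf (a) By scaling we may take $\sigma=\frac12$. Consider
\[
g=dr^2+\sinh^2r\,d\theta^2+b^2g_{\Sp^2},\qquad b=\frac1{2\cosh(r/2)} .
\]
Put $T=\tanh(r/2)$. Take an orthonormal frame with $e_1=\partial_r$ and $e_2$ parallel to $\partial_\theta$. The curvature operator is diagonal in the basis $e_i\wedge e_j$, with sectional curvatures
\begin{gather*}
K_{12}=-1,\qquad K_{34}=b^{-2}-\tfrac14T^2\geq\tfrac{15}4,\\
K_{13}=K_{14}=\tfrac14(1-2T^2),\qquad K_{23}=K_{24}=\tfrac14(1+T^2).
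\end{gather*}
For a diagonal curvature operator, $I$ is the sum of the two smallest of $K_{12}+K_{34}$, $K_{13}+K_{24}$ and $K_{14}+K_{23}$. So $I=1-T^2/2\geq\frac12$. Also $B=R/2-\max\sec=-T^2/2\geq-\frac12$, and $\sec\geq-1$. The two lowest Ricci eigenvalues have sum $-1-T^2/2\geq-\frac32$.

(b) Take the product of $\Sp^1$ with the paraboloid $\{z=|x|^2\}\subset\R^3\times\R$. The radial and tangential sectional curvatures of the paraboloid are $4(1+4|x|^2)^{-2}$ and $4(1+4|x|^2)^{-1}$. Hence $I=B=8(1+4|x|^2)^{-2}$, while $r/|x|^2\to1$.

(c) The universal cover of a connected sum of standard manifolds is a sum of copies of $\Sp^4$ and $\Sp^3\times\R$ along a tree. So $\pi_2=0$, which excludes $\R^2\times\Sp^2$. If such a sum has $\pi_1=\mathbb Z$, then its graph has a cycle or one summand is an $\Sp^3$-bundle over $\Sp^1$. In both cases it contains a nonseparating 3-sphere, so $H_3(\,\cdot\,;\mathbb Z_2)\neq0$. This excludes $\R^3\times\Sp^1$.
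\eop

We end with two consequences. By the first, no exotic $\R^4$ satisfies the hypotheses of our theorems.

\begin{thm}
(a) A simply connected, one-ended manifold as in Theorem \ref{main} or Theorem \ref{decay} is diffeomorphic to $\R^4$.

(b) A complete, connected, noncompact 4-manifold with $\Ric\geq0$, $I>0$ and $\liminf_{r\to\infty}r^2I>1$ is diffeomorphic to $\R^4$ or to an isometric quotient of $\Sp^3\times\R$.
\end{thm}

\pf (a) Since $\Sp^3\times\R$ is an infinite sum of 4-spheres, $M$ is a sum of 4-spheres along a locally finite tree with one end. So $M$ is an increasing union of smooth closed 4-balls, each in the interior of the next. Hence $M\cong\R^4$.

(b) By (\ref{bi}) we have $B\geq I/2$, so Theorem \ref{decay} applies. Let $\widetilde M$ be the universal cover.

If $\widetilde M$ has more than one end, then $\widetilde M=N\times\R$ with $N$ compact, by the Cheeger--Gromoll theorem. By (\ref{prod}), $\Ric_N>0$, so the deck group preserves the splitting. The Ricci flow deforms $N$ equivariantly to a round sphere \cite{H82}. Thus $M$ is diffeomorphic to an isometric quotient of $\Sp^3\times\R$.

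If $\widetilde M$ has one end, then $\widetilde M\cong\R^4$ by the argument for (a), and so $\pi_1(M)$ is torsion free. A summand covered by $\Sp^3\times\R$, or a cycle in the graph of the sum, would give a 3-sphere in $\widetilde M$ with two noncompact sides. So $M$ is a sum of 4-spheres along a tree, and $M=\widetilde M$.
\eop

\end{document}
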